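# Deterministic conflict resolution takes $k\log n/(\log k)^{1/3}$ rounds, up to a power of $\log\log n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 1985, the deterministic time needed to resolve a conflict among $k$ of $n$ stations on a collision channel has been known only to lie between $\Omega(k\log n/\log k)$ and $O(k\log(n/k))$. We show that neither bound is tight when a successful packet names its sender. For $k\le n^{1-\varepsilon}$ the answer is $k\log n/(\log k)^{1/3}$, up to a factor $O((\log\log n)^{4/3})$. We also obtain a superlinear lower bound for deterministic broadcasting in undirected radio networks of polynomial radius.

## 1. The problem and the results

An unknown set $X\subseteq[n]$ of at most $k$ stations is *active*. In each round an algorithm queries a set $T\subseteq[n]$, and the stations of $T\cap X$ transmit. Everyone observes one of three outcomes:

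- *silence*, if $T\cap X=\emptyset$;
- a *success*, together with the name $x$, if $T\cap X=\{x\}$;
- a *collision*, otherwise.

Queries may depend on earlier outcomes. Let $\mathrm{CR}(n,k)$ be the least worst-case number of rounds in which a deterministic algorithm makes every active station succeed.

### Previous results

The tree algorithms of Capetanakis, Hayes, and Tsybakov and Mikhailov [1] give $\mathrm{CR}(n,k)=O(k+k\log(n/k))$. Komlós and Greenberg [2] obtained the same bound nonadaptively. Greenberg and Winograd [3] proved the lower bound $\Omega(k\log n/\log k)$.

Recent accounts [4, 5] still list these bounds. For $k=\sqrt n$ they leave open the whole range from the trivial $k$ to $k\log n$. A preprint of Vaya [6] announces a lower bound $\Omega(k\log n)$; Theorem 1 shows that no such bound holds in the model above.

### New results

**Theorem 1.** For $2\le k\le n/2$,
$$\mathrm{CR}(n,k)=O\!\left(\frac{k\log(n/k)}{(\log\min\{k,n/k\})^{1/3}}\right).$$

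**Theorem 2.** Fix $\varepsilon\in(0,1)$. For large $n$ and $2\le k\le n^{1-\varepsilon}$,
$$\mathrm{CR}(n,k)=\Omega_\varepsilon\!\left(\frac{k\log n}{(\log k)^{1/3}(\log\log n)^{4/3}}\right).$$

Thus the tree algorithm is asymptotically suboptimal whenever both $k$ and $n/k$ tend to infinity. For $k=n^\alpha$ with fixed $0<\alpha<1$,
$$\mathrm{CR}(n,k)=k(\log n)^{2/3+o(1)}.$$

For deterministic broadcasting in unknown undirected radio networks with $n$ nodes and radius $D$, the known bounds are $\Omega(n\log n/\log(n/D))$, due to Kowalski and Pelc [7], and $O(n\log D)$, due to Kowalski [8]. In the following range the former is only $\Omega(n)$.

**Theorem 3.** For $n^\varepsilon\le D\le n^{1-\varepsilon}$, such broadcasting requires $\Omega_\varepsilon\big(n(\log n)^{2/3}/(\log\log n)^{4/3}\big)$ rounds.

### Related techniques

Goodrich and Hirschberg [9] combined *spreading* with *deferral*. They spread stations into buckets, postpone unresolved pieces, and recursively spread the union of those pieces. They used this to improve the constant in the expected time of a randomized protocol, and did not address the gap above. (Their closing question, whether $O(k)$ deterministic tests suffice, already has a negative answer by [3] when $n$ is superpolynomial in $k$.)

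Our algorithm has a similar outline. We spread stations and defer collided sets at many scales, and re-test a deferred set whenever one of its members succeeds. This starts cascades like those in peeling decoders [10]. In the lower bound, the adversary declares collisions and postpones choosing the stations responsible. Its choice of a maximal family is the standard spreadness device used, for example, in [11].

## 2. The algorithm

In this section logarithms are binary.

**Proposition 4.** For $N\ge q\ge2$ there is a deterministic algorithm that resolves every $X\subseteq[N]$ in $O\big((|X|+q)\log N/(\log q)^{1/3}\big)$ rounds.

To deduce Theorem 1, take $q=\min\{k,\lfloor n/k\rfloor\}$. Split $[n]$ into $\lceil k/q\rceil$ blocks of size at most $N=\lceil nq/k\rceil$, and treat them in turn. The terms $|X|+q$ sum to at most $3k$ over the blocks, and $\log N=O(\log(n/k))$.

To prove the proposition, put
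$$L=\log N,\quad \omega=\log q,\quad \Delta=\omega^{2/3},\quad \lambda=\lceil\omega^{1/3}\rceil,\quad r=\lceil L/\lambda\rceil,\quad m_i=\lceil q^{i/r}\rceil .$$

### 2.1 Spreading functions

**Lemma 5.** There are maps $h_i:[N]\to[m_i]$, $1\le i\le r$, such that every $Z\subseteq[N]$ satisfies
$$\sum_{i=1}^r\min\{2m_i,\ |Z|-|h_i(Z)|\}=O(|Z|L/\Delta).$$

*Proof.* Choose all values independently and uniformly. Fix $Z$ of size $z\ge1$, and put
$$\Gamma=(1-2^{-\omega/r})^{-1}=O(1+r/\omega)=O(L/\Delta).$$

The indices with $q^{i/r}\le z$ contribute at most $4z\Gamma$, by summing a geometric series.

There are at most $1+r\Delta/\omega=O(L/\Delta)$ indices with $z<q^{i/r}\le z2^\Delta$. Each contributes at most $z$.

Let $R$ be the sum of $z-|h_i(Z)|$ over the remaining indices. Expose the values on $Z$ one at a time. A value of $h_i$ repeats an earlier one with conditional probability at most $z/m_i$. Taking the product over the remaining indices,
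$$\mathbb E\,2^{\Delta R}\le\prod_i(1+2^\Delta z/m_i)^z\le e^{z\Gamma}.$$
Hence $R\ge 2z(L+\Gamma)/\Delta$ has probability at most $N^{-2z}$. Since $\sum_{z\ge1}\binom Nz N^{-2z}<1$, one choice works for every $Z$. ∎

### 2.2 The procedure

An active station is *pending* until it succeeds. To *test* a set means to query it with all previously successful stations removed. For each level $i\in[r]$ we keep a list of disjoint deferred sets, called *cells*. All lists start empty.

Run $\mathrm{Solve}(r,[N])$, where **Solve$(i,S)$** does the following.

1. Partition $S$ by the value of $h_i$. Cut each class into as few cells of size at most $2^{\lambda(i-1)}$ as possible.
2. Arrange the cells in as few groups of at most $2^\lambda$ cells as possible. Make the cells of each group the leaves of a binary tree of depth at most $\lambda$.
3. Scan the root of each tree in turn. To *scan* a node, test the union of its cells.
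   - On silence, do nothing.
   - On a success, run a cascade, described below.
   - On a collision at an internal node, scan its left child and then its right child.
   - On a collision at a leaf, *defer* the cell by adding it to list $i$. If the list now has $2m_i$ cells, choose $m_i$ of them, call Solve$(i-1,\cdot)$ on their union, and then remove them from the list.
4. If list $i$ is nonempty, call Solve$(i-1,\cdot)$ on the union of its cells, and then empty it.

A **cascade** starts with a queue holding the station that has just succeeded. While the queue is nonempty, remove a station $y$ and test every listed cell, at any level, that contains $y$. Add each newly successful station to the queue. The lists do not change during a cascade.

Cells at level 1 are singletons and are never deferred. By induction on $i$, Solve$(i,S)$ terminates with no pending station in $S$. All decisions depend only on public outcomes, so every station can follow the procedure.

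### 2.3 Analysis

Let $E$ be the total number of deferrals.

**Lemma 6.** $E=O(|X|L/\Delta)$.

*Proof.* We claim that outside cascades no listed cell contains exactly one pending station. A cell has at least two when it is listed. If it loses stations in a cascade, it is tested after the last loss. Had exactly one remained, that test would have caused another loss. This proves the claim.

A cell has no pending station when it leaves its list. Therefore it loses at least two stations in a single cascade, counting the station that starts the cascade. Charge the cell to that cascade.

Consider a cascade whose set of successful stations is $Z$. At most $2m_i$ cells of level $i$ are charged to it. These cells are disjoint, and each contains two members of $Z$ with the same value of $h_i$. So their number is also at most $|Z|-|h_i(Z)|$. Apply Lemma 5 and sum over the cascades, whose sets $Z$ partition $X$. ∎

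**Lemma 7.** If there are $c_i$ calls at level $i$, then $c_im_i\le |X|+q$.

*Proof.* This is clear if $c_i\le1$, so suppose $c_i\ge2$.

If a call at level $j$ makes at least two recursive calls, each receives at least $m_j$ cells. For each call at level $i$, take its lowest ancestor in the recursion tree, possibly itself, that has a sibling. The chosen ancestors are pairwise incomparable, so their input sets are disjoint. Each of these input sets contains at least $m_i$ active stations. ∎

*Proof of Proposition 4.* Cascades use at most $r|X|$ tests.

A call at level $i$ that receives $b$ cells has $|S|\le b2^{\lambda i}$; take $b=1$ for the first call. It creates at most $b2^\lambda+m_i$ cells, and hence at most $b+m_i$ trees. By Lemma 7, at most $E+1+r(|X|+q)$ roots are tested in total.

Every other scanned node is a child of a collision node. Every collision node is an ancestor, possibly improper, of either a deferred leaf or an internal collision node with no colliding child.

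In the latter case the left child was a success: had it been silent, the right child would have collided. There are therefore at most $|X|$ nodes of the latter kind, and at most $(\lambda+1)(E+|X|)$ collision nodes.

The total number of tests is
$$O\big(r(|X|+q)+\lambda(E+|X|)\big)=O\big((|X|+q)L/\omega^{1/3}\big).\qquad∎$$

## 3. A pairing lemma

Lemma 5 says that a set of stations cannot explain too many collisions. The lower bound needs a converse. If many stations each lie in sets of large total weight, then some collection of stations meets a large weight of those sets twice.

**Lemma 8.** Let $\mathcal F$ be a list of $N\ge1$ sets with weights $0<g_B\le2a$, and let $r,s$ be positive integers. Suppose every element of a finite set $H$ lies in at most $r$ members of $\mathcal F$, whose total weight is at least $12as$. Suppose also that
$$\sum_{B:\ |B\cap H'|\ge2}g_B\le a|H'|\qquad\text{for every }H'\subseteq H. \tag{1}$$
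Then, with $\Lambda=2(1+\ln 2N)$,
$$|H|\le 8^4N\Lambda\,(90\Lambda r)^{8r/s}(2N)^{16r/s^2}.$$

*Proof.* Assume $H\ne\emptyset$, and call $|B\cap H|/|H|$ the *density* of $B$.

**Step 1: choosing a scale.** At least half of the elements of $H$ lie in no set of density below $1/(2N)$. For each such $x$, sort the sets containing it by density. Greedily form $s$ consecutive groups, each of weight in $[10a,12a]$.

The sizes of these groups sum to at most $r$. The logarithms of their largest-to-smallest density ratios sum to at most $\ln2N$. By averaging, some group $G(x)$ has size at most $j=2r/s$ and density ratio at most $e^\Delta$, where $\Delta=2\ln(2N)/s$.

Round the largest density in $G(x)$ up to an integer power of $e$, and keep the most frequent value $\rho\ge1/(2N)$. We get $H_1\subseteq H$ with $|H_1|\ge|H|/\Lambda$ such that all sets in $G(x)$, for $x\in H_1$, have density in $[\rho e^{-\Delta-1},\rho]$.

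Put $m=\lceil1/(12\Lambda\rho)\rceil\le N$. The densities of all members of $\mathcal F$ sum to at most $r$. Hence at most $Am$ different sets occur in these groups, where $A=12\Lambda re^{\Delta+1}$.

**Step 2: random patterns.** Draw $x_1,\dots,x_m$ independently and uniformly from $H_1$. Their *pattern* is the subfamily $\bigcup_iG(x_i)$. Since $j\ge1$, the number $\Pi$ of possible patterns satisfies
$$\Pi\le A^{jm}(1+1/A)^{Am}\le(eA)^{jm}.$$

A given member of $G(x_i)$ occurs in another of the $m$ groups with probability at most $(m-1)\Lambda\rho\le1/12$. So the expected weight lost to repetitions is at most $am$. With probability at least $1/2$, the pattern therefore has weight at least $8am$.

By Cauchy–Schwarz, two independent sequences have the same pattern, of weight at least $8am$, with probability at least $1/(4\Pi)$.

**Step 3: equal patterns force shared entries.** In that event, more than $m/4$ entries of the first sequence occur in the second. Otherwise, remove the groups of the shared entries from the pattern. Weight at least $5am$ remains, and each remaining set contains two distinct elements of the two sequences. This contradicts (1), since there are at most $2m$ such elements.

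The probability of so many shared entries is at most $2^m(m/|H_1|)^{m/4}$. Comparing this with $1/(4\Pi)$ gives $|H_1|\le8^4m(eA)^{4j}$, which implies the lemma. ∎

## 4. The adversary

From now on,
$$L=\ln n,\qquad \ell=\ln L,\qquad \omega=\ln k,\qquad \delta=\varepsilon/6.$$

When $\omega<\ell^2$, Theorem 2 follows from the Greenberg–Winograd bound $\Omega(kL/\omega)$. For completeness, here is a proof of that bound in our model.

Keep $\lfloor k/2\rfloor$ disjoint *open* sets, initially of size at least $n/k$, each to contain two active stations. If a query contains at least a $1/k$ fraction of an open set, shrink that set to the intersection and answer collision. Otherwise delete the query from all open sets and answer according to the stations already fixed. When a set has fewer than $2k$ elements, close it and fix two of them as active. The product of the sizes falls by at most a factor $k$ per round. So closing all sets takes at least $\lfloor k/2\rfloor\ln(n/2k^2)/\omega$ rounds, as required.

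For larger $k$, Theorem 2 follows from the next statement by taking $X=X_0\cup\{v\}$ with $v\in V$.

**Proposition 9.** Let $n$ be large and $e^{\ell^2}\le k\le n^{1-\varepsilon}$. There is $t=\Theta_\varepsilon(kL/(\omega^{1/3}\ell^{4/3}))$ with the following property. For every deterministic algorithm there are answers to its first $t$ queries, and sets $X_0,V\subseteq[n]$, such that:

- $|X_0|\le k/2$ and $|V|\ge n^{1-\delta}/2$;
- the answers are correct whenever $X_0\subseteq X\subseteq X_0\cup V$;
- no station of $V$ is named in a success.

We construct a randomized adversary that achieves this with positive probability. It explains collisions fractionally, by weights on stations, and commits to actual stations only when that is cheap.

### 4.1 State

Let $c>0$ be sufficiently small in terms of $\varepsilon$, and let $n$ be sufficiently large. Set
$$r=\Big\lfloor\frac{cL}{\omega^{1/3}\ell^{4/3}}\Big\rfloor,\quad M=10\ell,\quad a=Mr,\quad t=\Big\lfloor\frac{kr}{200}\Big\rfloor,$$
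$$W_0=\frac{k}{1000\ell},\quad p=\frac{W_0}{n},\quad \eta=pn^\delta.$$
Since $\ell^2\le\omega\le L$, we have $r\to\infty$ and $a\le10cL/\ell=o(L)$.

The adversary maintains:

- a set $U$ of stations not yet excluded, initially $[n]$;
- a set $K\subseteq U$ of stations *committed* to be active, initially empty;
- weights $w_x\ge0$ supported on $U$, initially all equal to $p$;
- a number $Z$, the total dropped weight, initially $0$;
- a list of sets called *obligations*, initially empty, each of which must eventually contain two active stations.

Each obligation $B$ carries a nominal weight $u_B$, a loss $z_B$, and a growth factor $f_B$. Write
$$w(S)=\sum_{x\in S}w_x,\qquad g_B=e^{2\ell z_B},\qquad d_x=\sum_{B\ni x}g_B.$$

### 4.2 Operations

**Commit.** To commit a set of stations, add it to $K$ and discard every obligation containing at least two members of $K$. There are three rules.

- (a) If $g_B>2a$, or $f_B>2a$, or $|w(B)-u_B|>1/4$, commit at most two stations of $B\cap U$ so that $B$ is discarded.
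- (b) If $x\in U\setminus K$ lies in more than $r$ obligations, commit $x$.
- (c) If $H\subseteq U\setminus K$ satisfies $\sum_{B:|B\cap H|\ge2}g_B>a|H|$, commit $H$.

The state is *stable* if no rule applies.

**Drop.** To drop $x$, add $w_x$ to $Z$. For each obligation $B\ni x$, add $w_x$ to $z_B$ and subtract it from $u_B$. Then set $w_x=0$.

**Clean.** Apply the commit rules until the state is stable. If some $x$ has $w_x>\eta$, or is committed and has positive weight, drop one such $x$ and repeat. Otherwise stop; the state is then *clean*.

**Toss.** This operation applies in a clean state to a query $T$ with $w(T)\ge L^{-2}$.

Choose $S\subseteq T\cap\operatorname{supp}w$ with $L^{-2}\le w(S)\le2L^{-2}$. Choose an inclusion-maximal family $J$ of obligations, possibly empty, such that
$$P=S\cap\bigcap J\qquad\text{satisfies}\qquad w(P)\ge L^{-2-10|J|}.$$
Stability gives $|J|\le r$. By maximality, every nonempty family $I$ of obligations disjoint from $J$ satisfies
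$$w\Big(P\cap\bigcap I\Big)\le L^{-10|I|}w(P). \tag{2}$$

Let $z=\max_{B\in J}z_B$, or $z=0$ if $J$ is empty. Put
$$O=\Big(\bigcup J\Big)\setminus P,\qquad u=1-z,\qquad \pi=w(P)/u.$$
Toss a coin with heads probability $\pi$.

- *Heads.* Divide the weights on $P$ by $\pi$, and set those on $O$ to zero. Replace the obligations in $J$ by the single obligation $P$, with $(u_P,z_P,f_P)=(u,z,1)$.
- *Tails.* Set the weights on $P$ to zero, and divide those on $O$ by $1-\pi$. For $B\in J$, replace $u_B$ by $(u_B-\pi u)/(1-\pi)$ and $f_B$ by $f_B/(1-\pi)$.

A toss preserves every $w_x$ in expectation and does not change $Z$.

**Answering a query $T$.**

1. While $w(T)\ge L^{-2}$, toss and then clean. After heads, answer collision and end the round.
2. If no heads occurred, drop the remaining stations of positive weight in $T$ one at a time, cleaning after each.
3. Then give the answer that is correct for the active set $K$. If it is silence or a success, remove $T\setminus K$ from $U$.

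The support of $w$ never grows, and every drop or tails shrinks it. Every commit enlarges $K$. So the whole process has bounded length.

### 4.3 Invariants

The following statements hold by simultaneous induction.

**(I1)** Every query answered by a collision contains an obligation or two committed stations. Indeed, a new obligation $P$ lies inside the query and inside every obligation it replaces.

**(I2)** We have $1-z_B\le u_B\le f_B$. For tails, use $u\le1-z_B\le u_B$. In a stable state $g_B\le2a\le L$, so
$$z_B\le\tfrac12,\qquad \tfrac14\le w(B)\le2f_B.$$
In particular, every toss has $1/2\le u\le1$ and $\pi\le4L^{-2}\le1/2$.

**(I3)** Every toss has $\pi\ge w(P)\ge L^{-2}e^{-a}\ge n^{-\delta}$. Tosses start from clean states. Hence at all times $w_x\le\eta n^\delta\le n^{-4\delta}$, and a station of positive weight lies in at most $r+1$ obligations.

**(I4)** Tosses and drops start from stable states and at most double $f_B$ and $g_B$. So $1\le f_B,g_B\le4a$ always.

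**(I5)** Every obligation has at least two members in $U$, so rule (a) can be carried out. This holds at creation by (I3). Later, $U$ shrinks only in clean states and only by stations of weight zero, so (I2) and (I3) apply.

### 4.4 The potential

For a nonempty family $I$ of obligations, define
$$y_I=\begin{cases}w(B)-u_B,&I=\{B\},\\ w(\bigcap I),&|I|\ge2,\end{cases}\qquad \theta_I=\prod_{B\in I}\frac{L^4}{f_B^2},\qquad Q=\sum_I\theta_Iy_I^2.$$
Each factor of $\theta_I$ lies in $[L^2,L^4]$.

Let $\varphi(v)=v\max\{0,\ln(v/p)\}$, with $\varphi(0)=0$, and put
$$\Psi=a|K|+\frac{\delta L}{2}Z+\sum_x\varphi(w_x)+\sum_B\Big[M(2-|B\cap K|)+g_B+2f_B\ln\frac{8a}{f_B}\Big]+Q.$$
All terms are nonnegative, and initially $\Psi=0$.

**Lemma 10.** The commit rules do not increase $\Psi$.

*Proof.* Only $a|K|$ can increase. Rule (a) costs at most $2a$. It removes one of the terms $g_B$, $2f_B\ln(8a/f_B)$ or $\theta_{\{B\}}y_{\{B\}}^2$ of size at least $2a$. Rule (b) costs $a=Mr$ and saves at least $M$ for each of more than $r$ obligations. Rule (c) is paid for by the discarded terms $g_B$. ∎

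**Lemma 11.** A toss increases $\Psi$ by at most $30\ell\pi$ in expectation.

*Proof.* We first show that $Q$ increases by at most $\pi$ in expectation.

*Families meeting $J$.* If $I\cap J\ne\emptyset$, the term of $I$ disappears on heads. On tails, $|y_I|$ grows by at most the factor $1/(1-\pi)$, while $\theta_I$ is multiplied by at most $(1-\pi)^2$. So this term falls in expectation by at least
$$\pi\theta_Iy_I^2. \tag{3}$$

*Families disjoint from $J$.* Here $\theta_I$ is unchanged, and $y_I$ changes by $(\mathbf 1_{\rm heads}-\pi)(\alpha_I-\gamma_I)$, where
$$\alpha_I=\frac{w(P\cap\bigcap I)}{\pi},\qquad \gamma_I=\frac{w(O\cap\bigcap I)}{1-\pi}.$$
The change has mean zero, so the term rises in expectation by at most $\pi\theta_I(\alpha_I^2+\gamma_I^2)$.

Since $\gamma_I\le2\sum_{B\in J}y_{I\cup\{B\}}$, Cauchy–Schwarz gives
$$\theta_I\gamma_I^2\le4r\,\theta_I\sum_{B\in J}y_{I\cup\{B\}}^2\le\sum_{B\in J}\theta_{I\cup\{B\}}\,y_{I\cup\{B\}}^2.$$
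Different pairs $(I,B)$ give different families $I\cup\{B\}$. Thus the savings (3) pay for all the $\gamma$ terms.

By (2), $\alpha_I\le L^{-10|I|}$. Each station of $P$ lies in at most $r$ obligations, so $\sum_{|I|=j}\alpha_I\le r^j$. Therefore
$$\sum_I\theta_I\alpha_I^2\le\sum_{j\ge1}(rL^{-6})^j\le2L^{-5}.$$

*New families.* On heads, $y_{\{P\}}=0$ and $y_{I\cup\{P\}}=\alpha_I$. The new terms total at most $2L^{-1}$.

So $Q$ rises in expectation by at most $\pi(2L^{-5}+2L^{-1})\le\pi$.

*The other terms.* For $0<b\le1$ we have $b\,\varphi(v/b)\le\varphi(v)+v\ln(1/b)$. Hence $\sum\varphi(w_x)$ rises in expectation by at most
$$w(P)\ln\frac1\pi+w(O)\ln\frac1{1-\pi}\ \le\ \pi(2\ell+M|J|)+\sum_{B\in J}2f_B\ln\frac1{1-\pi}.$$
The last sum is exactly the expected decrease of the terms $2f_B\ln(8a/f_B)$ for $B\in J$.

On heads, removing $J$ also saves at least $M|J|+\sum_{B\in J}g_B$. The new obligation costs at most $2M+1+\sum_{B\in J}g_B+2\ln(8a)$.

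The total expected increase is at most $\pi(24\ell+2)\le30\ell\pi$. ∎

A drop does not increase $Q$. It leaves $y_{\{B\}}$ unchanged and can only decrease the other $y_I$, which are nonnegative. So dropping $x$ increases $\Psi$ by at most
$$w_x(\delta L/2+4\ell d_x)-\varphi(w_x)\ \le\ L^2w_x, \tag{4}$$
where we used $d_x\le2a(r+1)$.

If $w_x>\eta$, then $\varphi(w_x)\ge\delta Lw_x$. The drop then does not increase $\Psi$, provided $d_x\le\delta L/(8\ell)$. Call a drop *bad* if $x\notin K$ and $d_x>\delta L/(8\ell)$.

The next lemma is the step that determines the exponent $1/3$.

**Lemma 12.** Every run has at most $tn^{3\delta}$ bad drops.

*Proof.* We group the bad drops by the ages of their obligations and apply Lemma 8 to each group.

*Mark* an obligation when it is created and whenever $\lfloor\log_2g_B\rfloor$ increases. Call a toss or drop that produces a mark an *event*. At most $t$ obligations are created, so by (I4) there are at most $2\ell t<n$ events. Each event marks at most $r+1$ obligations.

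Let $\Sigma_v$ be the first stable state after event $v$, and put $R=\lceil n^\delta\rceil$. For a power $\tau=R^i$, $i\ge0$, and a positive multiple $v$ of $\tau$, let $\mathcal F(\tau,v)$ consist of the obligations of $\Sigma_v$ marked in the last $\tau R$ events. Then
$$|\mathcal F(\tau,v)|\le\min\{t,\ (r+1)\tau R\}.$$

Consider a bad drop of $x$ made after exactly $v_0$ events. Give an obligation last marked at event $v_1$ the age $v_0-v_1+1$. At most $2/\delta$ age ranges $[\tau,\tau R)$ occur. So the obligations containing $x$ in one such range carry at least a $\delta/2$ fraction of $d_x$.

Let $v$ be the largest multiple of this $\tau$ not exceeding $v_0$. All those obligations were last marked at or before event $v$. They belong to $\mathcal F(\tau,v)$, and their values $g_B$ have at most doubled since $\Sigma_v$. Also $x\in U\setminus K$ in $\Sigma_v$. Thus, in that state,
$$\sum_{B\in\mathcal F(\tau,v),\ B\ni x}g_B\ge\frac{\delta^2L}{32\ell}.$$
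Assign $x$ to the pair $(\tau,v)$.

Apply Lemma 8 to the stations assigned to one pair. Its hypotheses hold by stability of $\Sigma_v$, with
$$s=\Big\lfloor\frac{\delta^2L}{384\,\ell a}\Big\rfloor\ge\frac{\delta^2\omega^{1/3}}{7680\,c\,\ell^{2/3}}\ge1.$$
Since $\ln 2t\le2\omega$,
$$\frac{r\ln 2t}{s^2}=O(c^3L/\delta^4),\qquad r\ln(90\Lambda r)=O(r\ell)=o(L).$$
For small $c$, at most $|\mathcal F(\tau,v)|\,n^\delta$ stations are therefore assigned to the pair.

Each station is dropped at most once, and each $\tau$ has at most $2\ell t/\tau$ values of $v$. The number of bad drops is at most
$$(2/\delta)\cdot2\ell t\cdot(r+1)Rn^\delta\le tn^{3\delta}.\qquad∎$$

### 4.5 Proof of Proposition 9

**The final potential is small.** The expected sum of $\pi$ over all tosses equals the expected number of heads, which is at most $t$. By Lemma 11, tosses contribute at most $30\ell t$ to the expected final potential.

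By (4) and (I3), the drops that can increase $\Psi$ contribute as follows:

- bad drops contribute at most $tn^{3\delta}L^2n^{-4\delta}\le t$;
- drops of committed stations contribute at most $|K|$;
- drops of the remaining weight of a query contribute at most $1$ per round.

Since $|K|\le\Psi/2$, the final potential satisfies $\mathbb E\Psi\le64\ell t\le ak/16$. With probability at least $3/4$ we have $\Psi\le ak/4$. In that case, for small $c$,
$$|K|\le k/4,\qquad Z\le \frac{ak}{2\delta L}\le W_0/4.$$

**The total weight is nearly preserved.** The quantity $w(U)+Z$ is a martingale starting at $W_0$. It changes only in tosses. Since $w(O)\le4ar$, the change has conditional variance at most $\pi(1+(8ar)^2)\le\pi L^4$.

The final variance is thus at most $tL^4\le kL^5$. This is $o(W_0^2)$, because $k\ge L^\ell$. By Chebyshev's inequality, some run ends with
$$|K|\le k/4,\qquad W_0/2\le w(U)\le5W_0/4.$$

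Fix such a run and put $V=\operatorname{supp}w$. The final state is clean, so $V\cap K=\emptyset$ and $|V|\ge W_0/(2\eta)=n^{1-\delta}/2$.

**Meeting the remaining obligations.** Select each $x\in V$ independently with probability $40\ell w_x$. The number $\xi$ selected in a given obligation has mean at least $10\ell$, by (I2). Hence
$$\Pr(\xi\le1)\le2\,\mathbb E\,2^{-\xi}\le2L^{-5}.$$
For each obligation with $\xi\le1$, add two of its members from $V$.

The expected number of stations chosen is at most $50\ell W_0+4tL^{-5}\le k/4$. Fix a choice of at most $k/4$ stations, and let $X_0$ be its union with $K$.

Now let $X_0\subseteq X\subseteq X_0\cup V$. Every collision answer is correct for $X$ by (I1). Every other answer is correct because $K\subseteq X\subseteq U$. Only committed stations were named in successes. This proves Proposition 9 and Theorem 2. ∎

## 5. Broadcasting in radio networks

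The network is an unknown connected undirected graph with labels $[n]$, and every node is within distance $D$ of the source. Nodes know $n$, $D$ and their own labels. In each synchronous round, a listening node receives a message exactly when one neighbour transmits. Collisions are indistinguishable from silence, and messages may be arbitrarily long. A node other than the source stays silent until it first receives a message.

*Proof of Theorem 3.* We use a layered network, as in [7]. Put $k=\lfloor n/(4D)\rfloor$ and $h=\lfloor(D-1)/2\rfloor$.

There are hubs $v_0,\dots,v_h$, with source $v_0$, and disjoint layers $A_0,\dots,A_{h-1}$. Hub $v_i$ is adjacent to all of $A_i$, and $v_{i+1}$ is adjacent to a nonempty set $Y_i\subseteq A_i$. Unused labels are finally attached to $v_h$. The radius is at most $2h+1\le D$.

Suppose the network is built up to $v_i$. The unbuilt part is silent until $v_i$ first transmits, say in round $t_i$. If $v_i$ never transmits, broadcasting fails.

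Choose a universe of $\lfloor n/2\rfloor$ unused labels. While $v_{i+1}$ is silent, the behaviour that a label $x$ would have in $A_i$ depends only on $x$ and the transmissions of $v_i$. Regard the set of labels that would transmit in a round as a query. The effect of $A_i$ on the built network is determined by the answer to that query with active set $A_i$. This defines a deterministic query algorithm.

Apply Proposition 9 to the $t$ rounds following $t_i$, obtaining $X_0$ and $V$. We have $|V|/k\ge n^{\Omega_\varepsilon(1)}$ and $t=o(k\log n)$, so
$$\binom{|V|}{\lfloor k/2\rfloor}>2^t.$$
Two different $\lfloor k/2\rfloor$-subsets of $V$ therefore have the same intersection parities with all $t$ queries. Let $Y_i$ be their symmetric difference. Set $A_i=X_0\cup Y_i$, and take any remaining label for $v_{i+1}$.

No query meets $Y_i$ in exactly one label. By induction on the rounds, the real execution agrees with the simulated one, and $v_{i+1}$ receives nothing through round $t_i+t$.

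Each stage uses at most $3k/2+1$ labels, so at least $n/2$ labels always remain. Hub $v_h$ stays uninformed for at least
$$ht=\Omega_\varepsilon\big(n(\log n)^{2/3}/(\log\log n)^{4/3}\big)$$
rounds. ∎

## 6. What is not proved

- A factor $(\log\log n)^{4/3}$ remains between Theorems 1 and 2, and Theorem 2 does not cover $k=n^{1-o(1)}$.
- The maps of Lemma 5 are fixed in advance and work for every input, but they are not explicit.
- The algorithm uses the names of successful senders, as in the channel model of [9]. With only anonymous $0/1/2^+$ feedback, Theorem 2 still holds and improves [3], but Theorem 1 is not claimed.
- For broadcasting we improve only the lower bound.
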